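\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corr}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\nr}[1]{\|#1\|_\rho}
\newcommand{\pf}[1]{\medskip\noindent{\bf Proof of #1:}}

\begin{document}

\title[Klein-Gordon equations in tubes]
{Quadratic Klein-Gordon equations in waveguides with one infinite direction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
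We prove global existence and sharp decay for small solutions of Klein-Gordon equations with quadratic nonlinearities in a tube $\R\times\Omega$. The cross-section $\Omega$ is an arbitrary smooth bounded domain in the line or the plane, the boundary conditions are of Dirichlet or Neumann type, and the mass lies outside a set of measure zero. The solutions decay like $t^{-1/2}$. The distribution of their energy among transverse modes and velocities converges, and no energy escapes to infinitely high modes. The results cover every Lorentz invariant quadratic nonlinearity.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns small real solutions of
\begin{equation}\label{1.1}
\begin{cases}
(\square+m^2)u=F(u),\\
u(0,\cdot)=u_0,\quad \partial_tu(0,\cdot)=u_1
\end{cases}
\end{equation}
in a tube. The variables are $(t,x,y)\in\R_+\times\R\times\Omega$, and
$$\square=\partial_t^2-\partial_x^2-\Delta_\Omega .$$
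The cross-section $\Omega\subset\R^d$ is a bounded domain with smooth boundary, and $d=1$ or $d=2$. Thus $\R\times\Omega$ is a strip in the plane or a pipe of arbitrary shape in three-space. On the wall we prescribe one of the conditions
\begin{equation}\label{1.2}
u|_{y\in\partial\Omega}=0\qquad\text{or}\qquad \partial_\nu u|_{y\in\partial\Omega}=0 .
\end{equation}
The function $F\in C^\infty(\R)$ satisfies $F(0)=F'(0)=0$. Nothing is assumed about its sign or its growth.

The data are smooth and compatible to infinite order. This means that all the time derivatives $\partial_t^ku(0,\cdot)$, computed from the equation, obey \eqref{1.2}. We also require that, for a fixed $B\ge1$,
\begin{equation}\label{1.3}
u_0=u_1=0\ \text{ for } |x|>B,\qquad
\|u_0\|_{H^{N_0}(\R\times\Omega)}+\|u_1\|_{H^{N_0-1}(\R\times\Omega)}\le\eps .
\end{equation}

Our first result is that such solutions exist globally and decay at the linear rate.

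\begin{theorem}\label{thm1}
There is an integer $N_0$ with the following property. Fix $\Omega$ and one of the conditions \eqref{1.2}. Then there is a set $\mathcal Z\subset(0,\infty)$ of measure zero such that, if $m>0$, $m\notin\mathcal Z$, and $F$ and $B$ are as above, there are $\eps_0,C>0$ for which the following holds. For compatible smooth data satisfying \eqref{1.3} with $\eps<\eps_0$, the problem \eqref{1.1}, \eqref{1.2} has a global smooth solution, and
\begin{equation}\label{1.4}
|u(t,x,y)|\le C\eps(1+t)^{-1/2}.
\end{equation}
\end{theorem}

By scaling, one may instead fix $m>0$ and take almost any dilate of $\Omega$.

The second result describes where the energy goes. Introduce hyperbolic coordinates by
\begin{equation}\label{1.5}
t+B+1=\tau\cosh z,\qquad x=\tau\sinh z,
\end{equation}
so that $z$ labels the ray of velocity $\tanh z$. If $\lambda^2$ is an eigenvalue of $-\Delta_\Omega$ and $E_\lambda$ is the projection onto its eigenspace, put
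$$\cD_\lambda(\tau,z)=\frac\tau2\int_\Omega\bigl(|\partial_\tau E_\lambda u|^2+(m^2+\lambda^2)|E_\lambda u|^2\bigr)\,dy .$$
Let $\mathbb F(u)=\int_0^uF$. The conserved energy is
$$\mathbb E(u)=\iint\Bigl(\tfrac12\bigl(|\nabla_{t,x,y}u|^2+m^2u^2\bigr)-\mathbb F(u)\Bigr)\,dx\,dy .$$

\begin{theorem}\label{thm2}
For the solutions in Theorem \ref{thm1}, each $\cD_\lambda(\tau,z)$ converges uniformly in $z$ to a limit $\cD_\lambda^\infty(z)$ as $\tau\to\infty$, and
\begin{equation}\label{1.6}
\sum_\lambda\int_\R\cD^\infty_\lambda(z)\cosh z\,dz=\mathbb E(u).
\end{equation}
Moreover $\limsup_{t\to\infty}t^{1/2}\|u(t,\cdot)\|_{L^\infty}>0$ unless $u\equiv0$.
\end{theorem}

So \eqref{1.4} is sharp for every nonzero solution, and there is no cascade of energy to high transverse modes.

Some derivative nonlinearities are included as well. Among the quadratic forms $Q(u,u',u'')$ that are affine in $u''$, those invariant under the Lorentz group of $\R^{1+1+d}$ are exactly
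\begin{equation}\label{1.7}
Q=c_1u^2+c_2\bigl((\partial_tu)^2-|\nabla_{x,y}u|^2\bigr)+c_3\,u\,\square u .
\end{equation}

\begin{corr}\label{cor}
Theorem \ref{thm1} remains true, with the same set $\mathcal Z$, if $F(u)$ is replaced by any nonlinearity of the form \eqref{1.7}.
\end{corr}

When $F$ has subcritical growth, for instance $F=u^2$, global existence by itself follows from conservation of energy, and the new information is \eqref{1.4} and Theorem \ref{thm2}. For general $F$, and for \eqref{1.7}, existence depends on controlling the size of $u$, which the energy does not do. Some restriction on the nonlinearity is unavoidable. There are derivative nonlinearities for which small solutions on the line blow up \cite{KT}, and these are $y$-independent solutions in any Neumann tube.

Small solutions in waveguides $\R^n\times\Omega$ were constructed by Lesky and Racke \cite{LR} for $n\ge5$. Metcalfe, Sogge and Stewart \cite{MSS} reached $n\ge3$, for general quadratic quasilinear terms, and their paper is our starting point. In these dimensions the decay $t^{-n/2}$ of each massive mode is integrable. For massless modes when $n=3$ see \cite{MS,HS,HSW}. With two infinite directions there are results on $\R^2\times\mathbb T$, such as \cite{LTY,HTY}. With one infinite direction a quadratic term is far from perturbative, since $t^{-1/2}$ misses integrability by a power of $t$. The work that we know in this case concerns flat tori or other explicit transverse operators, and nonlinearities of higher order. Examples are \cite{HPTV,WY} for the cubic Schr\"odinger equation and \cite{FH} for short range Klein-Gordon equations.

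If there is no cross-section, the quadratic problem was solved by Delort \cite{D}; see also \cite{LS,HN,St}. For cubic systems on the line with finitely many masses see \cite{Su,Kim}. If there is no infinite direction, Bambusi, Bernier, Gr\'ebert and Imekraz \cite{BBGI} proved existence for times $\eps^{-r}$, with $r$ arbitrary, on any closed manifold and for almost every mass. To our knowledge, Theorem \ref{thm1} is the first result giving global decay for a quadratic equation in a tube of general cross-section.

We use the hyperboloids of Klainerman \cite{Kl}, normal forms as introduced by Shatah \cite{Sh}, and the reduction to ordinary differential equations along rays found in \cite{Kl,D,LS}. Three further difficulties must be overcome.

First, the frequencies $\omega_j=(m^2+\lambda_j^2)^{1/2}$ produce small divisors. Lower bounds of the type proved by Delort and Szeftel \cite{DS} hold for almost every mass, but they lose many powers of the \emph{largest} frequency. They are adequate for the almost conservation of sums of actions, which we use much as in \cite{BBGI}, but not for energy estimates. We prove an averaged bound, \eqref{2.6} below, which loses only three derivatives when $d\le2$. The energy identity can afford this loss if its low frequency factor is first put in normal form.

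Second, a mode with $\omega_l>\omega_j+\omega_k$ can decay resonantly into two lighter modes that move at different velocities. No choice of mass prevents this. On hyperboloids, however, a given longitudinal frequency passes through each such resonance only once, a mechanism familiar from plasma physics \cite{R}. We exploit this with a weight in frequency space, in the spirit of Alinhac's ghost weight \cite{A}, and obtain polynomial bounds for the linearized flow.

Third, the boundary prevents the eigenfunction expansion of a smooth solution from converging rapidly. We therefore measure transverse regularity by $\tau$-derivatives.

The argument does not cover $d\ge3$, general quasilinear terms, or the masses in $\mathcal Z$. We also make no claim about the asymptotic phases of the modes.

In \S2 we prove the small divisor estimates, and in \S3 two estimates for linear equations in the tube. In \S4 we set up a continuity argument and derive pointwise bounds along rays. The energy estimates, and the proofs of the results stated above, are in \S5.

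\section{Spectral estimates for the cross-section $\Omega$}

Let $\lambda_1^2\le\lambda_2^2\le\cdots$ be the eigenvalues of $-\Delta_\Omega$ with the chosen boundary condition, and let $e_j$ be real orthonormal eigenfunctions. We write
$$f_j=\int_\Omega fe_j\,dy,\qquad \omega=(m^2-\Delta_\Omega)^{1/2},\qquad |f|_s=\|\omega^sf\|_{L^2(\Omega)} .$$
For $s\ge0$, $\cH^s$ is the domain of $\omega^s$. The projection onto the modes with $\omega_j\le R$ is $\Pi_R$, and $\Pi_R^\perp=I-\Pi_R$.

We need two known facts. The first follows from the Weyl formula with remainder $O(\lambda^{d-1})$, which holds for both boundary conditions \cite{See,P}:
\begin{equation}\label{2.1}
\#\{j:\ \lambda\le\lambda_j\le\lambda+1\}\le C(1+\lambda).
\end{equation}
In particular $O(R^2)$ frequencies lie below $R\ge1$, and $\sum\omega_j^{-s}<\infty$ for $s>2$.

The second is that $\cH^2$ consists of the functions in $H^2(\Omega)$ that satisfy the boundary condition, and is therefore an algebra. By interpolation and Sobolev's lemma,
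\begin{equation}\label{2.2}
|ff'|_s\le C|f|_2|f'|_s\quad(0\le s\le2),\qquad \|f\|_{L^\infty}\le C|f|_{4/3},
\end{equation}
and $\cH^1\subset L^q$ for all $q<\infty$. If $\tilde F$ is smooth and $f$ is real with $|f|_2\le1$, then $|\tilde F(f)-\tilde F(0)|_2\le C|f|_2$. For $c_{jkl}=\int_\Omega e_je_ke_l\,dy$ we get
\begin{equation}\label{2.3}
\sum_kc_{jkl}^2=\|e_je_l\|_{L^2}^2\le\|e_l\|_{L^\infty}^2\le C\omega_l^4 .
\end{equation}

\begin{lemma}\label{lem2.1}
There is an absolute constant $\nu\ge1$ such that for almost every $m>0$ there is $c>0$ for which the following bounds hold, with all choices of signs. First,
\begin{equation}\label{2.4}
|\omega_j\pm\omega_k\pm\omega_l|\ge c\max(\omega_j,\omega_k,\omega_l)^{-\nu}.
\end{equation}
Next, let $j_1\le\dots\le j_4$, write $\omega_{(i)}=\omega_{j_i}$, and put $\Delta=\max(\lambda_{j_4}^2-\lambda_{j_3}^2,\lambda_{j_2}^2-\lambda_{j_1}^2)$. Then
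\begin{equation}\label{2.5}
\begin{split}
|\omega_{(4)}-\omega_{(3)}-\omega_{(2)}-\omega_{(1)}|&\ge c\,\omega_{(4)}^{-\nu},\\
|\omega_{(4)}-\omega_{(3)}-\omega_{(2)}+\omega_{(1)}|&\ge c\,\Delta^2\omega_{(4)}^{-\nu}.
\end{split}
\end{equation}
Finally, for every $l$,
\begin{equation}\label{2.6}
\sum_{j,k}\frac{c_{jkl}^2}{|\omega_l\pm\omega_j\pm\omega_k|^2\,\min(\omega_j,\omega_k)^6}\le c^{-1}\omega_l^{2\nu}.
\end{equation}
\end{lemma}

\pf{Lemma \ref{lem2.1}} Let $\mu=m^2$ range over a compact interval $J\subset(0,\infty)$. Then $\omega_j\approx\langle j\rangle:=1+\lambda_j$, and $\partial_\mu\omega_j=1/(2\omega_j)$. Hence the largest of three or four frequencies, minus the sum of the others, has $\mu$-derivative at most $-1/(2\omega_{\min})$. Up to an overall sign, every other combination of three frequencies is at least $m$. So, for small $\eta$, the set of $\mu$ where one of the combinations in \eqref{2.4} or in the first line of \eqref{2.5} has modulus at most $\eta$ has measure $O(\langle j\rangle\eta)$, where $j$ is the largest index.

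For the second line of \eqref{2.5} we may assume $\Delta>0$. Call the combination $\Phi$, and put
$$\Delta_1=\lambda_{j_2}^2-\lambda_{j_1}^2,\qquad\Delta_2=\lambda_{j_4}^2-\lambda_{j_3}^2,\qquad \varrho=\frac{\omega_{(3)}+\omega_{(4)}}{\omega_{(1)}+\omega_{(2)}}\ge1 .$$
Then $(\omega_{(3)}+\omega_{(4)})\Phi=\Delta_2-\Delta_1\varrho$ and $(\omega_{(1)}+\omega_{(2)})\Phi=\Delta_2/\varrho-\Delta_1$. Also
$$-\partial_\mu\log\varrho=\frac{\omega_{(3)}\omega_{(4)}-\omega_{(1)}\omega_{(2)}}{2\omega_{(1)}\omega_{(2)}\omega_{(3)}\omega_{(4)}}\gtrsim\Delta\langle j_4\rangle^{-5}.$$
Use the first identity if $\Delta=\Delta_1$ and the second otherwise. The right side of that identity is monotone in $\mu$, with derivative $\gtrsim\Delta^2\langle j_4\rangle^{-6}$. Thus $\{|\Phi|\le\Delta^2\eta\}$ has measure $O(\langle j_4\rangle^7\eta)$.

There are $O(\langle j\rangle^6)$ tuples with largest index $j$. We take $\eta=\langle j\rangle^{-16}$, apply the Borel-Cantelli lemma, and discard the null sets where one of these combinations vanishes. This gives \eqref{2.4} and \eqref{2.5} for $\nu\ge16$.

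In \eqref{2.6} we may assume $j\le k$. If $\lambda_k-\lambda_j>C_0\langle l\rangle$, with $C_0$ large, then the divisor is at least $\omega_l$. By \eqref{2.3} these terms contribute at most $C\omega_l^4\sum\omega_j^{-6}$. Let $\Sigma_l(\mu)$ be the sum of the remaining terms, and let $\vartheta=9/10$. The monotonicity noted above gives
$$\int_J|\omega_l\pm\omega_j\pm\omega_k|^{-\vartheta}\,d\mu\lesssim\langle l\rangle$$
uniformly in $j,k$. By \eqref{2.1}, only $O(\langle l\rangle^2\langle j\rangle)$ indices $k$ remain for each $j$. Using $(\sum x_i^2)^{\vartheta/2}\le\sum|x_i|^\vartheta$, H\"older's inequality and \eqref{2.3}, we obtain
$$\int_J\Sigma_l^{\vartheta/2}\,d\mu\lesssim\langle l\rangle\sum_j\langle j\rangle^{-3\vartheta}\sum_k|c_{jkl}|^\vartheta
\lesssim\langle l\rangle^5\sum_j\langle j\rangle^{1-\vartheta/2-3\vartheta}.$$
The last series converges, since its exponent is $-2.15$. Therefore $\sum_l\langle l\rangle^{-8}\Sigma_l^{\vartheta/2}$ is finite for almost every $\mu$, which proves \eqref{2.6}. \qed

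\medskip
We let $\mathcal Z$ be the exceptional set in this lemma and fix $m\notin\mathcal Z$ from now on. The symbol $\nu'$ will denote absolute constants that can change from line to line.

Call an integer $n\ge0$ a \emph{cut with gap} $\ell>0$ if $n=0$ or $\lambda_{n+1}^2-\lambda_n^2\ge\ell$.

\begin{lemma}\label{lem2.2}
Let $n$ be a cut with gap $\ell$, and let $\sigma_1,\dots,\sigma_4\in\{\pm1\}$. If $\sum_{i:\,j_i>n}\sigma_i\ne0$, then
$$\Bigl|\sum_{i=1}^4\sigma_i\omega_{j_i}\Bigr|\ge c_\ell\,(\max\omega_{j_i})^{-\nu}.$$
Also, there is $\ell_0>0$ such that for every $R\ge1$ some cut $n$ with gap $\ell_0$ satisfies $\omega_{n+1}>R$ and $\omega_j\le2R$ for $j\le n$.
\end{lemma}

\pf{Lemma \ref{lem2.2}} Order the indices and assume $\sigma_4=1$. If there is at most one minus sign, the sum is at least $2m$. If there are three, \eqref{2.5} applies. If there are two, the hypothesis forces $j_1\le n<j_4$. When $\sigma_3=1$ the sum is then at least $\omega_{(4)}-\omega_{(1)}\ge\ell/(2\omega_{(4)})$. When $\sigma_3=-1$ the cut must separate $j_1$ from $j_2$ or $j_3$ from $j_4$, so $\Delta\ge\ell$. The sum is $(\omega_{(4)}-\omega_{(3)})\pm(\omega_{(2)}-\omega_{(1)})$. It is at least $\ell/(2\omega_{(4)})$ for the upper sign, and \eqref{2.5} applies for the lower one.

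The last assertion holds because $[R^2,4R^2]$ contains $O(R^2)$ of the numbers $\omega_j^2$. \qed

\section{Linear estimates for waveguides $\R_+\times(\R\times\Omega)$}

In the coordinates \eqref{1.5},
\begin{equation}\label{3.1}
\tau^{1/2}(\square+m^2)\tau^{-1/2}=P+\frac1{4\tau^2},\qquad P=\partial_\tau^2+\omega^2-\tau^{-2}\partial_z^2 .
\end{equation}
Norms are taken at fixed $\tau$. We write $\|\cdot\|$ for the norm of $L^2(\R_z\times\Omega)$, and $\|\cdot\|_{2,s}$ and $\|\cdot\|_{\infty,s}$ for those of $L^2_z\cH^s$ and $L^\infty_z\cH^s$. For complex $f$ we put $f^+=f$ and $f^-=\bar f$.

Let $\zeta$ be dual to $z$ and let $\kappa=\zeta/\tau$. Functions of $\kappa$ are regarded as Fourier multipliers. In particular,
$$\varpi=(\omega^2-\tau^{-2}\partial_z^2)^{1/2}$$
acts on the $j$th mode by $\varpi_j(\kappa)=(\omega_j^2+\kappa^2)^{1/2}$. For real $v$ we set
$$\psi[v]=\varpi^{1/2}v+i\varpi^{-1/2}\partial_\tau v .$$

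Our first estimate concerns an oscillating potential of size $\tau^{-1/2}$. Gronwall's inequality alone would allow growth like $\exp(C\eps_1\tau^{1/2})$.

\begin{proposition}\label{prop3.1}
Let $r$ be a sufficiently large absolute constant, $\tau_0\ge2$, and $\eps_1$ small. Let $v$ be smooth, real and compactly supported, satisfy the boundary condition, and solve
$$Pv=Vv+G,\qquad\tau_0\le\tau\le\tau_1,$$
with $V$ real. Suppose that on each interval $[T,2T]\cap[\tau_0,\tau_1]$, $T=2^k\tau_0$, one can write $V=\tau^{-1/2}\re p+V_1$, where
\begin{equation}\label{3.2}
\begin{gathered}
\|p\|_{\infty,r}+T^{3/4}\|(i\partial_\tau-\omega)p\|_{\infty,r}+T\|V_1\|_{L^\infty}\le\eps_1,\\
\|p\|_{H^3_z\cH^r}+T^{1/2}\|V\|_{H^3_z\cH^2}\le\eps_1T^{1/8}.
\end{gathered}
\end{equation}
Then
\begin{equation}\label{3.3}
\|\psi[v](\tau)\|\le C\tau^{1/2+C\eps_1}\Bigl(\|\psi[v](\tau_0)\|+\int_{\tau_0}^\tau s^{-1/2}\|\varpi^{-1/2}G(s)\|\,ds\Bigr).
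\end{equation}
\end{proposition}

\pf{Proposition \ref{prop3.1}} We work on one dyadic interval. Commutators will be estimated by the following consequence of Young's inequality.

\smallskip
$(*)$ If $|k(\zeta,\zeta')|\le(1+|\zeta-\zeta'|)^2$, then the operator whose kernel on the Fourier side is $k(\zeta,\zeta')\hat f(\zeta-\zeta',y)$ has $L^2$ norm $O(\|f\|_{H^3_z\cH^2})$. If $f=f(z)$, the norm is $O(\|f\|_{H^3})$, and $k$ may then depend on the transverse mode.
\smallskip

\emph{Step 1: the weights.} Put $\Phi^\pm_{jkl}(\kappa)=\varpi_j(\kappa)+\varpi_k(\kappa)\pm\omega_l$ and
$$\cR=\{(j,k,l):\ \omega_j+\omega_k<\omega_l\}.$$
For a triple in $\cR$, the function $\Phi^-_{jkl}$ is even and convex, and has one positive zero $\kappa_*=\kappa_*(j,k,l)$. By \eqref{2.4} and convexity,
\begin{equation}\label{3.4}
\omega_l^{-\nu}\lesssim\kappa_*\le\omega_l,\qquad |\Phi^-_{jkl}(\kappa)|\gtrsim\omega_l^{-\nu-1}\bigl||\kappa|-\kappa_*\bigr| .
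\end{equation}
In all other cases, that is, for the sign $+$ or for triples outside $\cR$,
\begin{equation}\label{3.5}
\Phi^\pm_{jkl}(\kappa)\gtrsim\omega_l^{-\nu-1}(\omega_j+\omega_k).
\end{equation}
Indeed, this is clear for the sign $+$ or if $\omega_j+\omega_k\ge2\omega_l$, and otherwise it follows from \eqref{2.4}.

Let $\nu_1=5\nu+7$, so that $\sum_\cR\omega_l^{-\nu_1}\omega_l^{5\nu}<\infty$, and define
\begin{align*}
\rho(\kappa)&=1+\sum_\cR\frac{\omega_l^{-\nu_1}}{T^{-1/2}+||\kappa|-\kappa_*|},\\
\Gamma_T(\kappa)&=\sum_\cR\frac{\omega_l^{-\nu_1}}{\kappa_*}\int_{|\kappa|}^\infty\frac{\mathbf 1_{\{|s-\kappa_*|\le\kappa_*/2\}}}{T^{-1/2}+|s-\kappa_*|}\,ds .
\end{align*}
These functions satisfy
\begin{gather}
1\le\rho\lesssim T^{1/2},\qquad\rho(\kappa)\le(1+T^{1/2}|\kappa-\kappa'|)\rho(\kappa'),\label{3.6}\\
0\le\Gamma_T\lesssim\log T,\qquad|\Gamma_{2T}-\Gamma_T|\lesssim1,\label{3.7}\\
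\max(0,\tfrac12\rho-C)\le-\kappa\Gamma_T'\le\tfrac32\rho,\qquad|\Gamma_T'|\lesssim T^{1/8}\rho.\label{3.8}
\end{gather}
The first two lines follow by inspection and integration. For the first part of \eqref{3.8}, note that $|\kappa|/\kappa_*\in[\frac12,\frac32]$ on the support of the indicator, while off this support the corresponding term of $\rho$ is at most $2\omega_l^{-\nu_1}/\kappa_*$. For the second part, the terms of $\Gamma_T'$ with $\kappa_*\ge T^{-1/8}$ contribute at most $T^{1/8}\rho$. The others contribute at most $\sum\omega_l^{-\nu_1}\kappa_*^{-5}\lesssim1$.

Write $\nr{\phi}=\|\rho^{1/2}\phi\|$. By \eqref{3.6}, the quantity $(\rho(\zeta/\tau)/\rho(\zeta'/\tau))^{1/2}$ differs from $1$ by at most $T^{-1/2}|\zeta-\zeta'|$. So $(*)$ and \eqref{3.2} give the operator bounds
\begin{equation}\label{3.9}
\|\rho^{\pm1/2}(\re p)\rho^{\mp1/2}\|\lesssim\eps_1,\qquad
\|\rho^{\pm1/2}p_l\rho^{\mp1/2}\|\lesssim\eps_1\omega_l^{-r}.
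\end{equation}
The same holds for $\bar p_l$.

\emph{Step 2: the weighted equation.} The function $\psi=\psi[v]$ solves
$$\partial_\tau\psi=-i\varpi\psi+\frac{\dot\varpi}{2\varpi}\bar\psi+i\varpi^{-1/2}\bigl(V\varpi^{-1/2}\re\psi+G\bigr),\qquad\Bigl|\frac{\dot\varpi}{\varpi}\Bigr|\le\frac1\tau,$$
where $\dot\varpi=\partial_\tau\varpi$. Put
$$W=\exp(-K_0\eps_1\Gamma_T(\kappa)),\qquad\phi=W\psi .$$
The constant $K_0$ will be chosen below. As long as $K_0\eps_1$ is small, our implicit constants do not depend on it. By \eqref{3.6}--\eqref{3.8},
$$\Bigl|\frac{W(\zeta/\tau)}{W(\zeta'/\tau)}-1\Bigr|\lesssim T^{CK_0\eps_1}T^{-7/8}(1+|\zeta-\zeta'|)^2\rho(\zeta/\tau)^{1/2}\rho(\zeta'/\tau)^{1/2}.$$
Hence $(*)$ shows that $\rho^{-1/2}(WVW^{-1}-V)\rho^{-1/2}$ has norm $O(\eps_1T^{-9/8})$. With $U=\varpi^{-1/2}(\re p)\varpi^{-1/2}$, we conclude that
\begin{equation}\label{3.10}
\partial_\tau\phi=-i\varpi\phi+i\tau^{-1/2}U\re\phi+\frac{\dot\varpi}{2\varpi}\bar\phi+\frac{K_0\eps_1}\tau\kappa\Gamma_T'\phi+R_1+R_2,
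\end{equation}
where
$$\|\rho^{-1/2}R_1\|\lesssim\eps_1T^{-1}\nr\phi,\qquad\|R_2\|\le\|\varpi^{-1/2}G\|.$$
The operator $U$ is real and symmetric. So, by \eqref{3.8},
\begin{multline}\label{3.11}
\frac d{d\tau}\|\phi\|^2\le\tau^{-1/2}\im\iint(U\phi)\phi\,dy\,dz+\frac{1+CK_0\eps_1}\tau\|\phi\|^2\\
+\frac{(C-K_0)\eps_1}\tau\nr\phi^2+2\|R_2\|\,\|\phi\| .
\end{multline}
It remains to remove the first term on the right.

\emph{Step 3: a correction.} Identify functions of $y$ with their sequences of coefficients, and let $\phi\cdot\phi'=\sum\phi_j\phi_j'$. Define matrix multipliers by
$$(S_l)_{kj}=\frac{c_{jkl}}{(\varpi_j\varpi_k)^{1/2}},\qquad(M_l^\pm)_{kj}=\frac{(S_l)_{kj}}{\Phi_{jkl}^\pm+iT^{-1/2}} .$$
The functions $\varpi_k$ and $\varpi_k^{-1/2}$ are Lipschitz in $\kappa$, uniformly in $k$. By $(*)$, their commutators with $p_l^\pm$ have norm $O(\eps_1T^{-7/8}\omega_l^{-r})$. In particular,
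\begin{equation}\label{3.12}
\iint(U\phi)\phi\,dy\,dz=\frac12\sum_{l,\pm}\int p_l^\pm\,(S_l\phi)\cdot\phi\,dz+O(\eps_1T^{-7/8}\|\phi\|^2).
\end{equation}

In Hilbert-Schmidt norm we have
\begin{equation}\label{3.13}
\|M_l^\pm(\kappa)\|+T^{1/2}\|\partial_\tau M_l^\pm(\kappa)\|\lesssim\omega_l^{\nu'}\rho(\kappa),
\end{equation}
where $\partial_\tau$ is taken at fixed $\zeta$. Indeed, by \eqref{2.3}, the squares of the entries to which \eqref{3.5} applies sum to at most $C\omega_l^{\nu'}\sum_j\omega_j^{-3}$. There are $O(\omega_l^4)$ other entries, and each is $O(\omega_l^{\nu'}\rho)$ by \eqref{3.4}. Finally $|\partial_\tau\Phi^\pm|\le(|\Phi^\pm|+\omega_l)/\tau$, so differentiation multiplies each entry by $O(\omega_lT^{-1/2})$.

Now set
$$\cB(\phi,\phi')=\frac12\tau^{-1/2}\sum_{l,\pm}\int p_l^\pm\,(M_l^\pm\phi)\cdot\phi'\,dz .$$
The multipliers $M_l^\pm$ commute with $\rho$. If $r$ is large, \eqref{3.9}, \eqref{3.13} and $\rho\lesssim T^{1/2}$ therefore give
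\begin{align}
|\cB(\phi,\phi')|&\lesssim\eps_1T^{-1/2}\nr\phi\nr{\phi'},\label{3.14}\\
|\cB(\phi,\phi')|&\lesssim\eps_1\min\bigl(\|\phi\|\|\phi'\|,\ \|\rho^{-1/2}\phi\|\nr{\phi'},\ \nr\phi\|\rho^{-1/2}\phi'\|\bigr).\label{3.15}
\end{align}

We differentiate $\cB(\phi,\phi)$. Consider first the term $-i\varpi\phi$ in $\partial_\tau\phi$ and the term $\mp i\omega_lp_l^\pm$ in $\partial_\tau p_l^\pm$. After $\varpi$ is moved across $p_l^\pm$, these contribute
$$-\frac i2\tau^{-1/2}\sum_{l,\pm}\int p_l^\pm(S_l\phi)\cdot\phi\,dz-T^{-1/2}\cB(\phi,\phi).$$
By \eqref{3.12}, the real part of the first expression is the first term on the right of \eqref{3.11}, up to $O(\eps_1T^{-1}\nr\phi^2)$. The second expression is $O(\eps_1T^{-1}\nr\phi^2)$ by \eqref{3.14}. The following contributions are of that size as well:
\begin{itemize}
\item the commutator $[\varpi,p_l^\pm]$ and the rest of $\partial_\tau p_l^\pm$, since they have norm $O(\eps_1T^{-3/4}\omega_l^{-r})$ and $\|M_l^\pm\phi\|\lesssim\omega_l^{\nu'}T^{1/4}\nr\phi$;
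\item the derivatives of $\tau^{-1/2}$ and of $M_l^\pm$, by \eqref{3.13} and the proof of \eqref{3.14};
\item the second term on the right of \eqref{3.10}, by \eqref{3.9} and \eqref{3.14};
\item the third, fourth and fifth terms on the right of \eqref{3.10}, by \eqref{3.15}, \eqref{3.8} and $K_0\eps_1\le1$.
\end{itemize}
The term $R_2$ contributes $O(\eps_1\|R_2\|\|\phi\|)$.

Let $Y^2=\|\phi\|^2-\re\cB(\phi,\phi)$, which equals $(1+O(\eps_1))\|\phi\|^2$ by \eqref{3.15}. If $K_0$ is a large enough constant, the negative term in \eqref{3.11} absorbs all the multiples of $\nr\phi^2$, and we obtain
$$\frac{dY}{d\tau}\le\frac{1+C\eps_1}{2\tau}Y+C\|\varpi^{-1/2}G\| .$$
When we pass to the next dyadic interval, $Y$ changes by a factor $1+O(\eps_1)$, by \eqref{3.7} and \eqref{3.15}. There are $O(\log\tau)$ intervals, and $\|\psi\|\le\tau^{C\eps_1}\|\phi\|$. This proves \eqref{3.3}. \qed

\medskip
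The second estimate says that a product of three nearly free waves averages out in time.

\begin{proposition}\label{prop3.2}
Let $r\ge\nu+2$, $1\le T\le T'\le2T$ and $\Lambda=T^{1/4}$. Suppose that on $[T,T']$ we have $X_i=\Pi_\Lambda X_i$ for $i=1,2$, and
\begin{align*}
\|p\|_{\infty,r}+T^{3/4}\|(i\partial_\tau-\omega)p\|_{\infty,r}&\le A_0,\\
\|X_i\|_{2,1}+T^{1/2}\|(i\partial_\tau-\omega)X_i\|_{2,2}&\le A_i .
\end{align*}
Then
$$\Bigl|\int_T^{T'}\tau^{-1/2}\iint\re p\,\re X_1\,\re X_2\,dy\,dz\,d\tau\Bigr|\le CA_0A_1A_2 .$$
\end{proposition}

\pf{Proposition \ref{prop3.2}} For signs $\sigma=(\sigma_0,\sigma_1,\sigma_2)$ put
$$\mathcal T_\sigma(p,X_1,X_2)=\frac18\sum_{j,k,l}\frac{c_{jkl}}{\sigma_0\omega_l+\sigma_1\omega_j+\sigma_2\omega_k}\int p_l^{\sigma_0}X_{1,j}^{\sigma_1}X_{2,k}^{\sigma_2}\,dz .$$
By \eqref{2.6} and the Schwarz inequality,
$$|\mathcal T_\sigma|\lesssim\|p\|_{\infty,r}\min\bigl(\|X_1\|_{2,1}\|X_2\|_{2,2},\ \|X_1\|_{2,2}\|X_2\|_{2,1}\bigr).$$
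The derivative $i\frac d{d\tau}\sum_\sigma\mathcal T_\sigma$ equals $\iint\re p\re X_1\re X_2$, plus terms $\pm\mathcal T_\sigma$ in which $i\partial_\tau-\omega$ has been applied to one argument. We integrate by parts in $\tau$ and use $\|X_i\|_{2,2}\le\Lambda A_i$. After division by $A_0A_1A_2$, the boundary terms and the term with the derivative of $\tau^{-1/2}$ are $O(T^{-1/2}\Lambda)$. The term containing $(i\partial_\tau-\omega)p$ is $O(T^{1/2}T^{-3/4}\Lambda)=O(1)$. In the remaining terms we put $(i\partial_\tau-\omega)X_i$ in $L^2_z\cH^2$ and get $O(T^{1/2}T^{-1/2})=O(1)$. \qed

\section{Pointwise estimates along rays}

Since we shall prove that $u$ stays small, we may alter $F$ outside $[-1,1]$ and assume $F\in C_0^\infty(\R)$. Then \eqref{1.1} has a global smooth solution, by standard arguments. The energy inequality for $u$ and $\partial_tu$ bounds the $H^2$ norm on bounded time intervals, $H^2\subset L^\infty$ because $1+d\le3$, and higher regularity follows from the compatibility conditions.

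Put $w=\tau^{1/2}u$ and $\tau_0=B+1$. By finite propagation speed, $w=0$ for $|z|\ge\log\tau$. By \eqref{3.1},
\begin{equation}\label{4.1}
Pw=\cN-\frac w{4\tau^2},\qquad\cN=\tau^{1/2}F(\tau^{-1/2}w).
\end{equation}
Let $F(u)=b_2u^2+b_3u^3+O(u^4)$, and define
$$\Psi=w+i\omega^{-1}\partial_\tau w,\qquad\cN'=(\partial_\tau^2+\omega^2)w=\cN+\tau^{-2}(\partial_z^2w-w/4).$$
Then
\begin{equation}\label{4.2}
(i\partial_\tau-\omega)\Psi=-\omega^{-1}\cN' .
\end{equation}

We commute with $\partial^\alpha=\partial_z^{\alpha_1}\partial_\tau^{\alpha_2}$, which preserves the boundary condition. The energies are
$$\cE_\alpha^2=\|\partial_\tau\partial^\alpha w\|^2+\|\omega\partial^\alpha w\|^2+\tau^{-2}\|\partial_z\partial^\alpha w\|^2 .$$

The parameters are chosen in the following order. Fix an integer $r\ge\nu+5$ for which Proposition \ref{prop3.1} holds, and put
$$K=2r+10,\qquad s_0=K+r+2 .$$
Next fix $a\in(0,1/8]$ so small that $a\nu'\le1/8$ for the finitely many exponents $\nu'$ that occur below; these depend only on $\nu$ and $r$. Then put
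$$N_1=s_0+\lceil1/a\rceil+10,\qquad N=(K+1)(N_1+2),\qquad N_0=N+4 .$$
Finally we choose a small $\delta>0$, a large $C_*$, and then $\eps_0$. In expressions such as $\tau^{C\delta}$, the constant $C$ depends only on $N$. Constants implicit in $\lesssim$ may depend on $\delta$ and $C_*$, but not on $\eps$, $\tau$, $T$ or $\tau_1$.

Give $\alpha$ the weight $[\alpha]=K\alpha_1+\alpha_2$, and define
$$g_\alpha=\delta\max([\alpha]-K+1,\,1),\qquad
h_\alpha=\begin{cases}0,&[\alpha]<K,\\ \delta([\alpha]-2),&[\alpha]\ge K.\end{cases}$$
Both exponents increase with $[\alpha]$, and $h_\beta+h_\gamma\le h_{\beta+\gamma}$. We call $\beta$ \emph{low} if $|\beta|\le N-N_1$.

The part of the support of $u$ where $\tau\le\tau_0$ is bounded. So the local theory gives $|u|\le C\eps$ there, and $\cE_\alpha(\tau_0)\le C\eps$ for $|\alpha|\le N+1$. Until the end of the continuity argument in \S5 we assume that
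\begin{equation}\label{4.3}
\cE_\alpha(\tau)\le C_*\eps\tau^{g_\alpha},\qquad|\alpha|\le N,\quad\tau_0\le\tau\le\tau_1 .
\end{equation}

We begin with some direct consequences of \eqref{4.3}. The function $\partial^\alpha\cN$ is a finite sum of terms
\begin{equation}\label{4.4}
\tau^{-\theta}\tilde F(\tau^{-1/2}w)\,\partial^{\beta_1}w\cdots\partial^{\beta_q}w,\qquad q\ge2,\quad\beta_1+\dots+\beta_q\le\alpha,
\end{equation}
with $\theta\ge1/2$ and $\tilde F$ smooth and bounded. After subtracting $b_2\tau^{-1/2}\partial^\alpha(w^2)$ we may take $\theta\ge1$. After also subtracting $b_3\tau^{-1}\partial^\alpha(w^3)$ we may take $\theta\ge3/2$.

Suppose that $|\alpha|\le N+1$ and all $|\beta_i|\le N$. Put a factor of highest order in $L^2_z\cH^1$ and the others in $L^\infty_z\cH^1$. Since $\cH^1\subset L^{2q}$, we get
\begin{equation}\label{4.5}
\text{each term \eqref{4.4} is }O(\eps^2\tau^{-1/2+C\delta})\text{ in }L^2 .
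\end{equation}
The identity $\omega^2\partial^\alpha w=-\partial_\tau^2\partial^\alpha w+\partial^\alpha\cN'$ now gives $\|\partial^\alpha w\|_{2,2}\lesssim\eps\tau^{g_{\alpha+(0,1)}}$ for $|\alpha|\le N-2$. As $\|f\|_{\infty,2}^2\le2\|f\|_{2,2}\|\partial_zf\|_{2,2}$, it follows that
\begin{equation}\label{4.6}
\|\partial^\alpha w\|_{\infty,2}\lesssim\eps\tau^{(g_{\alpha+(0,1)}+g_{\alpha+(1,1)})/2},\qquad|\alpha|\le N-3 .
\end{equation}
By \eqref{2.2}, for $|\alpha|\le N-5$ we then have $\|\partial^\alpha\Psi\|_{\infty,2}\lesssim\eps\tau^{C\delta}$ and
\begin{equation}\label{4.7}
\|\partial^\alpha\cN'\|_{\infty,2}+\tau\bigl\|\partial^\alpha(\cN'-b_2\tau^{-1/2}w^2-b_3\tau^{-1}w^3)\bigr\|_{\infty,2}\lesssim\eps\tau^{-1/2+C\delta}.
\end{equation}

Iterating \eqref{4.2} gives
$$\omega^k\Psi-(i\partial_\tau)^k\Psi=\sum_{j<k}\omega^{k-2-j}(i\partial_\tau)^j\cN' .$$
Hence, if $R\ge1$ and $|\alpha|+k\le N-5$,
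\begin{align}
\|\Pi_R^\perp\partial^\alpha\Psi\|_{\infty,2}&\lesssim\eps\tau^{C\delta}(R^{-k}+R^{-2}\tau^{-1/2}),\label{4.8}\\
\|\Pi_R(\omega^k-(i\partial_\tau)^k)\partial^\alpha\Psi\|_{\infty,2}&\lesssim\eps R^k\tau^{-1/2+C\delta}.\label{4.9}
\end{align}
On an interval $T\le\tau\le2T$ we shall truncate at $L=T^a$, and write $\Psi^L=\Pi_L\Psi$ and $w^L=\Pi_Lw$. Taking $k=\lceil1/a\rceil$ in \eqref{4.8}, we get
\begin{equation}\label{4.10}
\|\Pi_L^\perp\partial^\beta\Psi\|_{\infty,2}\lesssim\eps T^{-1/2-3a/2},\qquad|\beta|\le N-N_1+3 .
\end{equation}

The next lemma is where we use the Hamiltonian structure. Let
$$I_n(\tau,z)=\sum_{j>n}\omega_j|\Psi_j(\tau,z)|^2 .$$

\begin{lemma}\label{lem4.1}
If $n$ is a cut with gap $\ell$, then
$$\sup_z|I_n(\tau',z)-I_n(\tau,z)|\lesssim\eps^2\tau^{-a},\qquad\tau_0\le\tau\le\tau'\le\tau_1,$$
with a constant that depends on $\ell$ but not on $n$.
\end{lemma}

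\pf{Lemma \ref{lem4.1}} By summing a geometric series, we may assume that $\tau,\tau'\in[T,2T]$. Let $I$ be the part of $I_n$ with $\omega_j\le L$. By \eqref{4.10}, $I_n-I=O(\eps^2T^{-1})$.

Fix $z$ and put $\theta=\tau^{-1/2}$. The variables $(w_j,\partial_\tau w_j)$ with $\omega_j\le L$ solve Hamilton's equations for $H=H_2+\theta H_3+\theta^2H_4$, up to a forcing term in the equations for $\partial_\tau w_j$. Here
$$H_2=\tfrac12|\Psi^L|_1^2,\qquad H_3=-\frac{b_2}3\int_\Omega(w^L)^3,\qquad H_4=-\frac{b_3}4\int_\Omega(w^L)^4 .$$
By \eqref{4.7} and \eqref{4.10}, the forcing term has $L^2(\Omega)$ norm $O(\eps T^{-1-3a/2+C\delta})$.

The Poisson brackets $\{H_2,\cdot\}$ and $\{I,\cdot\}$ multiply the monomial $\prod\Psi_{j_i}^{\sigma_i}$ by fixed nonzero multiples of $\sum\sigma_i\omega_{j_i}$ and of $\sum_{j_i>n}\sigma_i$, respectively. By \eqref{2.4} there is a real cubic polynomial $\chi_3$ with $\{H_2,\chi_3\}=H_3$. By Lemma \ref{lem2.2} there are real quartic polynomials $\chi_4$ and $H_4'$ with
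$$H_4+\tfrac12\{\chi_3,H_3\}=\{H_2,\chi_4\}+H_4',\qquad\{I,H_4'\}=0 .$$
There are $O(L^2)$ variables, and all the coefficients are $O(L^{\nu'})$.

The map $\mathcal C=\exp(\theta^2\{\chi_4,\cdot\})\exp(\theta\{\chi_3,\cdot\})$ acts on formal power series in $\theta$ and preserves brackets. It satisfies $\mathcal CH=H_2+\theta^2H_4'$ modulo $\theta^3$. Let $J=I+\theta J_3+\theta^2J_4$ be the truncation of $\mathcal C^{-1}I$. Then the polynomial $\{H,J\}$ is divisible by $\theta^3$.

Since $L^{\nu'}\le T^{1/8}$ and $|\Psi|_2\lesssim\eps T^{C\delta}$, along the solution we have
$$|J-I|\lesssim\eps^2T^{-1/4},\qquad|\{H,J\}|+|\dot\theta\,\partial_\theta J|\lesssim\eps^2T^{-5/4},\qquad|\nabla J|\lesssim\eps T^{C\delta}.$$
Including the forcing term, we find $|dJ/d\tau|\lesssim\eps^2T^{-1-a}$. The lemma follows. \qed

\medskip
We can now remove the growth from the pure $\tau$-derivatives.

\begin{lemma}\label{lem4.2}
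If $\beta$ is low and $k\le r$, then
\begin{equation}\label{4.11}
\|\partial_\tau^k\partial^\beta\Psi\|_{\infty,2}\lesssim\eps\tau^{h_\beta}.
\end{equation}
\end{lemma}

\pf{Lemma \ref{lem4.2}} If $[\beta]\ge K$, then \eqref{4.6} gives the exponent $\delta([\beta]+k+3-K/2)$, which is at most $h_\beta$. If $[\beta]<K$, then $\partial^\beta$ is a power of $\partial_\tau$. So it suffices to show that
\begin{equation}\label{4.12}
\|\partial_\tau^k\Psi\|_{\infty,2}\lesssim\eps,\qquad k\le s_0-2 .
\end{equation}

Given $R\ge1$, take the cut $n$ from the last part of Lemma \ref{lem2.2}, and let $\tau_R=\tau_0R^{2s_0/a}$. If $\tau_R\le\tau_1$, then \eqref{4.8} with $k=s_0+1$ gives
$$I_n(\tau_R,z)\lesssim\eps^2\tau_R^{C\delta}(R^{-2s_0-2}+\tau_R^{-1})\lesssim\eps^2R^{-2s_0},$$
provided that $\delta$ is small. By Lemma \ref{lem4.1} this bound persists for $\tau\ge\tau_R$. Thus
$$\|\Pi_{2R}^\perp\Psi(\tau)\|_{\infty,1/2}\lesssim\eps R^{-s_0},\qquad1\le R\le R_*:=(\tau/\tau_0)^{a/(2s_0)} .$$
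Lemma \ref{lem4.1} also gives $I_0\lesssim\eps^2$. Summing over dyadic $R$, we obtain $\|\Pi_{R_*}\Psi\|_{\infty,s_0}\lesssim\eps$. Since $R_*^{s_0}\le\tau^{a/2}$, \eqref{4.9} now gives \eqref{4.12} for $\Pi_{R_*}\Psi$. The remaining part is $O(\eps\tau^{C\delta}(R_*^{-1}+\tau^{-1/2}))=O(\eps)$ by \eqref{4.8}. \qed

\medskip
The last lemma of this section puts the low factors in the form needed in \S3.

\begin{lemma}\label{lem4.3}
Let $\beta$ be low. On $[T,2T]\cap[\tau_0,\tau_1]$ there is a function $p$, vanishing for $|z|\ge\log\tau$, such that
\begin{gather}
\|p\|_{\infty,r}+T^{1/2}\|\partial^\beta w-\re p\|_{\infty,2}+T^{3/4}\|(i\partial_\tau-\omega)p\|_{\infty,r}\lesssim\eps T^{h_\beta},\label{4.13}\\
\|\partial_z^kp\|_{\infty,r}\lesssim\eps T^{C\delta},\qquad k\le3.\label{4.14}
\end{gather}
\end{lemma}

\pf{Lemma \ref{lem4.3}} Define $\cQ(f,f')=\Pi_L\cQ(f,f')$ by
$$\cQ(f,f')_l=\frac{b_2}{4\omega_l}\sum_{j,k}\sum_{\sigma,\sigma'=\pm}\frac{c_{jkl}\,f_j^\sigma(f'_k)^{\sigma'}}{\sigma\omega_j+\sigma'\omega_k-\omega_l},\qquad\omega_l\le L .$$
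By \eqref{2.4}, the denominator is $\gtrsim\omega_l\max(\omega_j,\omega_k)^{-\nu-1}$ in modulus. Together with \eqref{2.3} this gives, uniformly in $L$,
$$|\cQ(f,f')|_2\lesssim|f|_r|f'|_r .$$
We take
$$p=\partial^\beta\bigl(\Psi^L+\tau^{-1/2}\cQ(\Psi^L,\Psi^L)\bigr).$$

By \eqref{4.9} and \eqref{4.11}, $\|\partial^\gamma\Psi^L\|_{\infty,r+2}\lesssim\eps T^{h_\gamma}$ for $\gamma\le\beta$. Since $h$ is superadditive, the quadratic part of $p$ is $O(\eps^2T^{h_\beta-1/2})$ in $L^\infty_z\cH^2$. In $L^\infty_z\cH^r$ it is larger by at most a factor $L^r\le T^{1/8}$. With \eqref{4.10}, this bounds the first two terms in \eqref{4.13}. The same argument, with \eqref{4.6} in place of \eqref{4.11}, gives \eqref{4.14}.

For the third term in \eqref{4.13}, note that by \eqref{4.2}, \eqref{4.7} and \eqref{4.10},
$$(i\partial_\tau-\omega)\Psi^L=-b_2\tau^{-1/2}\omega^{-1}\Pi_L(w^L)^2+O(\eps T^{-1+C\delta}).$$
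On the other hand, the definition of $\cQ$ gives
$$(i\partial_\tau-\omega)\cQ(\Psi^L,\Psi^L)=b_2\omega^{-1}\Pi_L(w^L)^2+O(\eps L^{\nu'}T^{-1/2+C\delta}).$$
Both error estimates hold in $L^\infty_z\cH^2$, and remain true after applying $\partial^\beta$. The main terms cancel. So $\|(i\partial_\tau-\omega)p\|_{\infty,r}\lesssim\eps L^{\nu'}T^{-1+C\delta}\lesssim\eps T^{-3/4}$. \qed

\section{Existence and decay theorems}

We continue to assume \eqref{4.3}. Commuting \eqref{4.1} with $\partial^\alpha$ gives
\begin{equation}\label{5.1}
P\partial^\alpha w=\partial^\alpha\cN+\mathcal L_\alpha,\qquad\mathcal L_\alpha=[P,\partial^\alpha]w-\partial^\alpha(w/4\tau^2).
\end{equation}
The term $\mathcal L_\alpha$ is a linear combination of expressions $\tau^{-k}\partial^{\alpha'}w$ and $\tau^{-k}(\tau^{-1}\partial_z)\partial^{\alpha'}w$, with $k\ge2$ and $|\alpha'|\le|\alpha|$. Therefore
\begin{equation}\label{5.2}
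\|\mathcal L_\alpha\|\le C\tau^{-2}\sum_{|\alpha'|\le|\alpha|}\cE_{\alpha'},\qquad
\|\varpi^{-1/2}\mathcal L_\alpha\|\le C\tau^{-2}\sum_{|\alpha'|\le|\alpha|}\|\psi[\partial^{\alpha'}w]\|,
\end{equation}
with $C$ independent of $C_*$ and $\delta$.

We first obtain a rough bound for one more derivative than \eqref{4.3} provides.

\begin{lemma}\label{lem5.1}
For $|\alpha|\le N+1$ we have $\|\partial^\alpha w\|_{2,1/2}\lesssim\eps\tau^{1/2+C\delta}$.
\end{lemma}

\pf{Lemma \ref{lem5.1}} Let $V=F'(\tau^{-1/2}w)$. By \eqref{4.12}, $V=2b_2\tau^{-1/2}w+O(\eps^2\tau^{-1})$. Apply Lemma \ref{lem4.3} with $\beta=0$, and recall that $|z|\le\log\tau$ on the supports. Using also \eqref{4.6}, we see that \eqref{3.2} holds for $2b_2p$, with $\eps_1\lesssim\eps$.

In $\partial^\alpha\cN-V\partial^\alpha w$ the derivatives of order $N+1$ cancel, so \eqref{4.5} applies to this difference. Let $Y=\sum_{|\alpha|\le N+1}\|\psi[\partial^\alpha w]\|$. If $\eps$ is small enough that $C\eps_1\le\delta$, then Proposition \ref{prop3.1}, \eqref{5.1} and \eqref{5.2} give
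$$Y(\tau)\lesssim\tau^{1/2+\delta}\Bigl(\eps\tau^{C\delta}+\int_{\tau_0}^\tau s^{-5/2}Y(s)\,ds\Bigr).$$
By Gronwall's inequality $Y\lesssim\eps\tau^{1/2+C\delta}$. Since $\omega\le\varpi$, this proves the lemma. \qed

\medskip
Next we record two properties of the multi-indices. If $[\beta]\le[\gamma]$ and $|\beta|+|\gamma|\le N$, then $|\beta|\le K|\gamma|\le K(N-|\beta|)$. So $|\beta|\le N-N_1-2$, and both $\beta$ and $\beta+(0,1)$ are low. Also,
\begin{equation}\label{5.3}
h_\beta+g_\gamma\le g_\alpha\quad\text{if}\quad[\beta]\le[\gamma]+1,\quad[\gamma]\le[\alpha],\quad[\beta]+[\gamma]\le[\alpha]+1 .
\end{equation}
This is clear if $[\beta]<K$. Otherwise $[\gamma]\ge K-1$, so $g_\gamma\le\delta([\gamma]-K+2)$ and $h_\beta+g_\gamma\le\delta([\alpha]+1-K)$.

Now let $|\alpha|\le N$ in \eqref{4.4}. Put a factor of largest weight, say $\partial^{\beta_1}w$, in $L^2_z\cH^1$. The other factors are low, and we estimate them by \eqref{4.11}. We have $g_{\beta_1}+\sum_{i\ge2}h_{\beta_i}\le g_\alpha$, because either all these $h_{\beta_i}$ vanish or $[\beta_1]\ge K$. Hence
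\begin{equation}\label{5.4}
\|\partial^\alpha\cN\|_{2,1}+\tau^{1/2}\|\partial^\alpha\cN-b_2\tau^{-1/2}\partial^\alpha(w^2)\|\lesssim\eps^2\tau^{g_\alpha-1/2}.
\end{equation}

The main step in the energy estimate is the following bound. It gains a factor $T^{1/2}$ over H\"older's inequality.

\begin{proposition}\label{prop5.2}
If $\beta$ is low, $|\alpha|,|\gamma|\le N$, and $\tau_0\le T\le T'\le\min(2T,\tau_1)$, then
\begin{equation}\label{5.5}
\Bigl|\int_T^{T'}\tau^{-1/2}\iint\partial^\beta w\,\partial^\gamma w\,\partial^\alpha w\,dy\,dz\,d\tau\Bigr|\lesssim\eps^3T^{h_\beta+g_\gamma+g_\alpha}.
\end{equation}
\end{proposition}

\pf{Proposition \ref{prop5.2}} We may change the spatial integral by $O(\eps^3T^{h_\beta+g_\gamma+g_\alpha-1/2})$. We make three such changes.

First, we replace $\partial^\beta w$ by $\re p$, using Lemma \ref{lem4.3}.

Second, we apply $\Pi_\Lambda$, $\Lambda=T^{1/4}$, to the other two factors. This is allowed because, by \eqref{2.2},
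$$\Bigl|\int_\Omega\re p\,(\Pi_\Lambda^\perp f)f'\,dy\Bigr|\le|\Pi_\Lambda^\perp f|_{-1}\,|f'\re p|_1\lesssim T^{-1/2}|p|_2|f|_1|f'|_1 .$$

Third, we apply to these factors the projection $\pi_Z$ onto $|\zeta|\le Z=T^{4/5}$. The errors have the form $\iint\re p\,((I-\pi_Z)f)f'$, where $f$ and $f'$ are projections of $\partial^\gamma w$ and $\partial^\alpha w$. By Lemma \ref{lem5.1} and \eqref{4.14}, they are at most
$$Z^{-2}\|\partial_zf\|\,\|\partial_z(f'\re p)\|\lesssim\eps^3T^{-3/5+C\delta}.$$

We are left with the integral in Proposition \ref{prop3.2}, with
$$X_1=\pi_Z\Pi_\Lambda\partial^\gamma\Psi,\qquad X_2=\pi_Z\Pi_\Lambda\partial^\alpha\Psi .$$
By \eqref{4.3}, $\|X_2\|_{2,1}\lesssim\eps T^{g_\alpha}$. By \eqref{4.2},
$$\|(i\partial_\tau-\omega)X_2\|_{2,2}=\|\pi_Z\Pi_\Lambda\partial^\alpha\cN'\|_{2,1}.$$
The contribution of $\cN$ to this norm is $O(\eps^2T^{g_\alpha-1/2})$ by \eqref{5.4}. By Lemma \ref{lem5.1}, that of $\tau^{-2}(\partial_z^2w-w/4)$ is at most
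$$CT^{-2}Z\Lambda^{1/2}\sum_{|\alpha'|\le N+1}\|\partial^{\alpha'}w\|_{2,1/2}\lesssim\eps T^{-23/40+C\delta}\lesssim\eps T^{-1/2}.$$
The same bounds hold for $X_1$, with $\gamma$ in place of $\alpha$. So Proposition \ref{prop3.2} and \eqref{4.13} give \eqref{5.5}. \qed

\pf{Theorem \ref{thm1}} We first improve \eqref{4.3}. Let $|\alpha|\le N$ and $v=\partial^\alpha w$. Then
$$\frac d{d\tau}\cE_\alpha^2=2\iint Pv\,\partial_\tau v-2\tau^{-3}\|\partial_zv\|^2\le2\iint(\partial^\alpha\cN+\mathcal L_\alpha)\,\partial_\tau v .$$
By \eqref{5.4}, replacing $\partial^\alpha\cN$ with $b_2\tau^{-1/2}\partial^\alpha(w^2)$ changes the time integral of the right side by $O(\eps^3\tau^{2g_\alpha})$. It remains to treat the terms
$$\tau^{-1/2}\iint\partial^\beta w\,\partial^\gamma w\,\partial_\tau v,\qquad\beta+\gamma=\alpha,\quad[\beta]\le[\gamma].$$

We integrate these by parts in $\tau$. The boundary terms, and the terms in which $\tau^{-1/2}$ is differentiated, are $O(\eps^3)$. If $\beta=0$, we write $v\partial_\tau v=\frac12\partial_\tau(v^2)$ and obtain the integrand in \eqref{5.5} with the pair $((0,1),\alpha)$ in place of $(\beta,\gamma)$. If $\beta\ne0$, we obtain it with the pairs
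$$(\beta+(0,1),\gamma)\qquad\text{and}\qquad(\beta,\gamma+(0,1)).$$
In each case the first index is low, the second has length at most $N$, and \eqref{5.3} applies. By Proposition \ref{prop5.2}, each dyadic interval contributes $O(\eps^3T^{2g_\alpha})$. Since $g_\alpha\ge\delta$, the sum is $O(\eps^3\tau^{2g_\alpha})$.

Let $\cE=\max_{|\alpha|\le N}\tau^{-2g_\alpha}\cE_\alpha^2$. Using \eqref{5.2}, we have shown that
$$\cE(\tau)\le C_0\eps^2+C_0\int_{\tau_0}^\tau s^{-3/2}\cE(s)\,ds+C(C_*,\delta)\eps^3,$$
where $C_0$ does not depend on $C_*$. By Gronwall's inequality, $\cE\le C_1\eps^2+C'(C_*,\delta)\eps^3$, with $C_1$ independent of $C_*$. Take $C_*^2=8C_1$ and then $\eps_0$ small. Then \eqref{4.3} holds with $C_*/2$ in place of $C_*$. By continuity, \eqref{4.3} and all its consequences hold for every $\tau_1$. In particular $|w|\lesssim\eps$ by \eqref{4.12}, so $u$ solves the equation with the original $F$.

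To prove \eqref{1.4} we need decay in $z$. Consider the energy along a ray,
$$\cD(\tau,z)=\tfrac12|\Psi|_1^2-\tau\int_\Omega\mathbb F(\tau^{-1/2}w)\,dy .$$
Since $w$ is small, $\cD\approx|\Psi|_1^2$. By \eqref{4.1} and \eqref{4.6},
$$|\partial_\tau\cD|\lesssim\eps\tau^{-2+C\delta}\cD^{1/2}+\tau^{-3/2}\cD .$$
If $e^{|z|}\ge\tau_0$, then $\cD$ vanishes at $\tau=e^{|z|}$. Otherwise $z$ is bounded and $\cD(\tau_0,z)\lesssim\eps^2$. In both cases integration gives
\begin{equation}\label{5.6}
|\Psi(\tau,z)|_1\lesssim\eps e^{-3|z|/4}.
\end{equation}
By \eqref{2.2} and \eqref{4.12},
$$\|w(\tau,z,\cdot)\|_{L^\infty(\Omega)}\lesssim|w|_1^{2/3}|w|_2^{1/3}\lesssim\eps e^{-|z|/2}.$$
Thus $|u|\lesssim\eps(\tau\cosh z)^{-1/2}$, which is \eqref{1.4}. \qed

\pf{Theorem \ref{thm2}} We have $\cD_\lambda=\frac12|E_\lambda\Psi|_1^2+O(\eps^2\tau^{-1})$. If the eigenvalue $\lambda^2$ occupies the indices $n<j\le n'$, then $n$ and $n'$ are cuts, and
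$$|E_\lambda\Psi|_1^2=(m^2+\lambda^2)^{1/2}(I_n-I_{n'}).$$
So Lemma \ref{lem4.1} gives the uniform convergence. The bound $|\Psi|_2\lesssim\eps$ makes the sum over $\lambda$ uniformly convergent. Hence $\cD(\tau,z)\to\sum_\lambda\cD_\lambda^\infty(z)$.

The energy flux through each hyperboloid $\tau=\text{const}\ge\tau_0$ is equal to $\mathbb E(u)$. This flux is
$$\iint\Bigl[\cosh z\Bigl(\tfrac12u_\tau^2+\tfrac1{2\tau^2}u_z^2+\tfrac12|\nabla_yu|^2+\tfrac{m^2}2u^2-\mathbb F(u)\Bigr)-\frac{\sinh z}\tau u_\tau u_z\Bigr]\tau\,dy\,dz .$$
By \eqref{4.6} and \eqref{5.6}, it differs from $\int\cD\cosh z\,dz$ by at most
$$C\eps^2\tau^{C\delta}\int_{|z|\le\log\tau}\bigl(\tau^{-1}e^{|z|/4}+\tau^{-2}e^{|z|}\bigr)\,dz,$$
which tends to zero. Since $\cD\cosh z\lesssim\eps^2e^{-|z|/2}$, dominated convergence gives \eqref{1.6}.

If $u\not\equiv0$, then $\mathbb E(u)>0$ because $u$ is small. So $\cD_\lambda^\infty(z)>0$ for some $\lambda$ and $z$. If $t^{1/2}\|u(t,\cdot)\|_{L^\infty}$ tended to zero, then so would $E_\lambda w(\tau,z,\cdot)$. As $\partial_\tau^2E_\lambda w$ is bounded, $\partial_\tau E_\lambda w$ would tend to zero too. This contradicts $\cD_\lambda^\infty(z)>0$. \qed

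\pf{Corollary \ref{cor}} For small $u$ the equation can be written as
$$\square u=\frac{c_2Q_0+c_1u^2-m^2u}{1-c_3u},\qquad Q_0=(\partial_tu)^2-|\nabla_{x,y}u|^2 .$$
Define $\varphi$ near $0$ by
$$\varphi''=-\frac{c_2\varphi'}{1-c_3u},\qquad\varphi(0)=0,\quad\varphi'(0)=1 .$$
Since $\square\varphi(u)=\varphi'\square u+\varphi''Q_0$, the function $\tilde u=\varphi(u)$ satisfies
$$\square\tilde u=\varphi'(u)\,\frac{c_1u^2-m^2u}{1-c_3u}=-m^2\tilde u+F(\tilde u),$$
where $F$ is smooth near $0$ and $F(0)=F'(0)=0$. This substitution preserves \eqref{1.2} and the compatibility conditions, and it preserves \eqref{1.3} up to a constant factor. We extend $F$ smoothly to $\R$, apply Theorem \ref{thm1} to $\tilde u$, and invert $\varphi$. \qed

\end{document}
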